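\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\SI}{\mathcal{SI}}
\newcommand{\SN}{\mathcal{SN}}
\newcommand{\BI}{\mathcal{BI}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\p}[1]{\medskip\noindent{\bf #1.}}
\newcommand{\step}[1]{\medskip\noindent\emph{Step #1.}}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SMod}{SMod}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
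\DeclareMathOperator{\pos}{pos}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\ind}{ind}

\title{Finiteness properties of the hyperelliptic Johnson filtration and of the Burau representation near $t=-1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Brendle, Margalit, and Putman found an infinite generating set for the hyperelliptic Torelli group. This group is the first term of the hyperelliptic Johnson filtration. We prove that in genus $g\ge2$ every term of the filtration has type $F_{g-2}$ and that no term has type $F_{g-1}$. Thus each term is finitely generated exactly when $g\ge3$, and finitely presented exactly when $g\ge4$. We prove an analogous theorem for the kernels of the Burau representation modulo the powers of $t+1$.
\end{abstract}

\section{Introduction}

This paper concerns two descending chains of groups, each beginning with a group for which Brendle--Margalit--Putman \cite{BMP} found generators:
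\begin{enumerate}\setlength{\itemsep}{0ex}
\item the hyperelliptic Johnson filtration, which begins with the hyperelliptic Torelli group; and
\item the kernels of the Burau representation modulo the powers of $t+1$, which begin with the kernel at $t=-1$.
\end{enumerate}
A group has \emph{type $F_d$} if it has a classifying space with finite $d$-skeleton. Type $F_1$ means finitely generated and type $F_2$ means finitely presented. Type $F_d$ implies the homological condition $FP_d$. We ask for which $d$ the groups in these chains have type $F_d$.

\p{Hyperelliptic Johnson filtration}
Let $\Sigma_g$ be a closed oriented surface of genus $g$, and let $\SMod_g$ be the centralizer of a hyperelliptic involution in its mapping class group. For $k\ge2$, let $\SN_g(k)$ be the kernel of the outer action of $\SMod_g$ on the quotient of $\pi_1(\Sigma_g)$ by the $k$th term of its lower central series. The group $\SI_g=\SN_g(2)$ is the \emph{hyperelliptic Torelli group}. The main theorem of \cite{BMP} says that it is generated by the infinitely many Dehn twists about symmetric separating curves.

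\begin{maintheorem}\label{thm:johnson}
Let $g\ge2$ and $k\ge2$. Every subgroup of $\SI_g$ that contains $\SN_g(k)$ has type $F_{g-2}$. The group $\SN_g(k)$ does not have type $FP_{g-1}$.
\end{maintheorem}

So for $g\ge3$ finitely many of the twists from \cite{BMP} generate $\SI_g$, and finite generation persists all the way down the filtration. For $g\ge4$ all of these groups are finitely presented. No other filtration by normal subgroups can do better: by Lemma~\ref{lem:sharp}, no nontrivial normal subgroup of $\SMod_g$ inside $\SI_g$ has type $FP_{g-1}$.

Theorem~\ref{thm:johnson} is false for the lower central series of $\SI_g$. Indeed, forgetting all but four branch points maps $\SI_g$ onto a nontrivial normal subgroup of a free group of rank two. Hence no term of that series after the first is finitely generated.

\p{Burau kernels}
Let $\BI_n(k)$ be the kernel of the unreduced Burau representation of the braid group $B_n$, reduced modulo $(t+1)^k$. Then $\BI_n=\BI_n(1)$ is the kernel at $t=-1$, and the intersection of all the $\BI_n(k)$ is the kernel of the Burau representation itself.

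\begin{maintheorem}\label{thm:burau}
Let $n\ge5$ and $k\ge1$, and set $g=\lfloor (n-1)/2\rfloor$. Then $\BI_n(k)$ has type $F_{g-2}$. If $n$ is odd or $k=1$, it does not have type $FP_{g-1}$.
\end{maintheorem}

We do not know whether the range is sharp when $n$ is even and $k\ge2$. Our proofs do not produce explicit generators or relations.

\p{Prior results}
Mess \cite{Mess} proved that $\SI_2$ is free of infinite rank. Brendle--Childers--Margalit \cite{BCM} proved that each $\SN_g(k)$ has cohomological dimension $g-1$ and that $H_{g-1}(\SI_g;\Z)$ is not finitely generated; see Spiridonov \cite{Spiridonov} for more on $g=3$. The closest earlier positive result is due to Luo--Watanabe \cite{LW}, who proved that $H_1(\SI_g;\Z)$ is finitely generated for $g\ge3$. They list finite generation of $\SI_g$ as open.

For the full mapping class group, Ershov--He \cite{EH} and Church--Ershov--Putman \cite{CEP} proved that each term of the Johnson filtration is finitely generated once the genus is large compared to the depth. Gaifullin \cite{Gaifullin} proved that the homology of the Torelli group is finitely generated in degrees at most $g-2$.

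\p{Approach of the paper}
We first treat $\BI_n$ and then descend through its nilpotent quotients. From Gaifullin \cite{Gaifullin} we take the plan of controlling one transvection at a time and then applying bounded generation of the symplectic group. From Luo--Watanabe \cite{LW} we take the idea that point pushing is what controls a transvection in the hyperelliptic setting. Those papers work with homology, on which the symplectic group acts. It does not act on a finite skeleton of a classifying space, and we compensate for this with the centrality of $K_2$.

Our height arguments are versions of those of Bieri--Neumann--Strebel, Bieri--Renz, and Renz \cite{BNS,BR,Renz}; see also \cite{FGS}. The use of commuting elements of nonzero height follows Meier--Meinert--VanWyk \cite{MMV}, and the use of Zariski density follows \cite{EH,CEP}. The weight argument in Lemma~\ref{lem:weights} is modeled on Hain's work on the Torelli group \cite{Hain}.

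\section{Outline of paper}\label{sec:outline}

\p{Background}
Let $D$ be a disk with $n$ marked points and let $\Sigma$ be its double cover branched over these points, with deck transformation $\iota$. A curve or subdisk of $D$ is \emph{even} or \emph{odd} according to the number of marked points it encloses. Each braid has a unique lift to $\Sigma$ fixing the boundary.

Suppose that $n=2g+1$. Set $V=H_1(\Sigma;\Z)$, with intersection form $\ip{\ ,\ }$, and let $\tau_v(u)=u+\ip{u,v}v$. The Dehn twist $T_y$ about an even curve acts on $V$ by $\tau_y^2$, where $y$ also denotes the class of a lift. The twist about an odd curve acts by $-1$ on the homology of the subsurface that it encloses and trivially on the orthogonal complement. By Arnol'd \cite{Arnold} and A'Campo \cite{ACampo}, the pure braid group fits into an exact sequence
\[ 1\to\BI_{2g+1}\to PB_{2g+1}\to\Sp_{2g}(\Z)[2]\to1, \]
where the last group is the level $2$ subgroup. By Brendle--Margalit \cite{BM}, we have $\BI_{2g+1}\cong\SI_g\times\Z$, with $\Z$ generated by $T_{\partial D}^2$. Also, $\BI_{2g+2}$ is isomorphic to the stabilizer in $\SI_{g+1}$ of a symmetric nonseparating curve, and it retracts onto $\SI_g$. Recall that type $F_d$ is preserved by extensions, retracts, and passage to subgroups of finite index.

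\p{The Main Proposition}
Let $n\ge5$ and $g=\lfloor(n-1)/2\rfloor$. Let $U$ be a finite-dimensional representation of $B_n$ over $\Q$ on which the standard generators act unipotently. We call a $B_n$-equivariant homomorphism $\vartheta:\BI_n\to U$ \emph{ample} if, for each $1\le h\le g-1$, the vectors $\vartheta(T_c^2)$ with $c$ enclosing $2h+1$ marked points span $U$.

\begin{proposition}\label{prop:main}
Let $K$ be a normal subgroup of $B_n$ contained in $\BI_n$, with $\BI_n/K$ nilpotent. Suppose there is an ample $\vartheta:\BI_n\to U$ such that every homomorphism $\BI_n\to\R$ vanishing on $K$ is the composite of $\vartheta$ with a linear map $U\to\R$. Then $K$ has type $F_{g-2}$.
\end{proposition}

Section~\ref{sec:tools} collects tools from homotopy theory. The proof then has four ingredients.
\begin{enumerate}\setlength{\itemsep}{0ex}
\item Pushing an even disk around $D$ adds only finitely many cells to a classifying space, in a range of dimensions (Section~\ref{sec:push}).
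\item Adjoining to $\BI_{2g+1}$ a braid that acts by a transvection does not affect finiteness in dimensions up to $g-2$ (Section~\ref{sec:trans}).
\item Bounded generation then gives the case $K=\BI_n$ (Section~\ref{sec:bounded}).
\item Twists about odd curves and distortion in nilpotent groups give the general case (Section~\ref{sec:proof}).
\end{enumerate}
In Section~\ref{sec:proof} we also check the hypothesis of Proposition~\ref{prop:main} for our two filtrations.

\section{Tools from homotopy theory}\label{sec:tools}

\subsection{Setup}

Fix $d\ge1$. We write $EN$ for a contractible free $N$-CW complex and $BN$ for its quotient. A free $N$-complex is \emph{bounded} if it has an $N$-map to a cocompact free $N$-complex. Equivalently, the classifying map from its quotient to $BN$ is homotopic to a map into a finite subcomplex. An arbitrary $N$-complex $A$ is \emph{$d$-bounded} if the $d$-skeleton of $EN\times A$ is bounded. This property passes to every $N$-complex that maps equivariantly to $A$. The group $N$ has type $F_d$ if and only if a point is $d$-bounded; see \cite[Section 7.2]{Geoghegan}.

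A group $L$ is \emph{$j$-finite over} a subgroup $L_0$ if the inclusion $BL^{(j)}\to BL$ is homotopic to a map into the union of $BL_0$ and a finite subcomplex. If moreover $L_0$ has type $F_j$, then so does $L$.

\begin{lemma}\label{lem:attach}
Let $A(L)$ be obtained from an $N$-complex $A$ by attaching an orbit of cells $N/L\times D^p$. For $L_0\le L$, let $A(L_0)$ be obtained using the same attaching map. Then $A(L)$ is $d$-bounded if either
\begin{enumerate}\setlength{\itemsep}{0ex}
\item $A(L_0)$ is $d$-bounded and $L$ is $(d-p)$-finite over $L_0$, or
\item $A$ is $d$-bounded and $L$ has type $F_{d-p}$ (no condition if $p>d$).
\end{enumerate}
\end{lemma}

\begin{proof}
The Borel construction of $A(L)$ is that of $A$ with $D^p\times BL$ attached, and only $D^p\times BL^{(d-p)}$ matters for the $d$-skeleton. In case (1), run the given homotopy in the second factor, absorbing it in a collar of $\partial D^p$. This moves the $d$-skeleton into the Borel construction of $A(L_0)$ together with finitely many cells. By homotopy extension, attaching finitely many cells preserves boundedness. Case (2) is case (1) with $L_0=1$.
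\end{proof}

\subsection{Twisted maps}

Let $N$ be normal in $G$ and let $\gamma\in G$. A \emph{$\gamma$-map} of $N$-complexes is a map $\phi$ with $\phi(\nu y)=\gamma\nu\gamma^{-1}\phi(y)$ for all $\nu\in N$. For example, translation by $\nu\in N$ is a $\nu$-map.

Suppose that $N$ has type $F_{d-1}$, and fix a $(d-2)$-connected cocompact free $N$-complex $X$ of dimension $d-1$. It admits a $\gamma$-map to itself for each $\gamma$. A \emph{sphere} is a map $S^{d-1}\to X$. For a set $W$ of spheres, form $X_W$ by attaching a free orbit of $d$-cells along each one. We say that $W$ \emph{kills} the spheres that are nullhomotopic in $X_W$. If $W'$ kills $\phi(W)$, then $\phi$ extends to a $\gamma$-map $X_W\to X_{W'}$. By obstruction theory, two $\gamma$-maps from a cocompact free complex of dimension at most $d-1$ to $X$ become equivariantly homotopic in $X_W$ for some finite $W$.

\begin{lemma}\label{lem:generate}
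Suppose that $G$ has type $F_d$ and $Q=G/N$ has type $F_{d+1}$. Let $\phi_i:X\to X$ be $\gamma_i$-maps, where the finitely many $\gamma_i$ generate $Q$ as a monoid. There is a finite set $W_0$ of spheres whose images under all composites of the $\phi_i$ together kill every sphere.
\end{lemma}

\begin{proof}
Let $\Omega$ be a $d$-connected cocompact simplicial $Q$-complex with trivial simplex stabilizers. Choose, $G$-equivariantly, a $(d-2)$-connected cocompact free $N$-complex $X_\sigma$ of dimension $d-1$ for each simplex $\sigma$. We require that $X_\rho\subset X_\sigma$ for $\rho\subset\sigma$ and that $X_v$ is a $G$-translate of $X$ for each vertex $v$. Also choose, $G$-equivariantly, $N$-retractions $r_{\sigma,v}:X_\sigma\to X_v$ for $v\in\sigma$.

Given $W_0$, let $W$ be the set of all its images, and let $X_v^+$ be the translate of $X_W$ containing $X_v$. Only finitely many maps occur up to the action of $G$. So we can choose a finite $W_0$ such that, for $v\in\rho\subset\sigma$ and $v'\in\sigma$, the following hold in $X_{v'}^+$:
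\begin{enumerate}\setlength{\itemsep}{0ex}
\item the restriction of $r_{\sigma,v'}$ to $X_\rho$ is homotopic to $r_{\sigma,v'}r_{\rho,v}$;
\item the restriction of $r_{\sigma,v'}$ to $X_v$ is homotopic to a translate of a composite of the $\phi_i$.
\end{enumerate}
By (2), the latter restriction extends to $X_v^+$.

Form $X_\sigma^+$ by attaching a cell to $X_\sigma$ along each sphere whose image under $r_{\sigma,v}$ is nullhomotopic in $X_v^+$. By (1), this does not depend on $v$, and $X_\rho^+\subset X_\sigma^+$. Since $r_{\sigma,v}$ is a retraction, it identifies $\pi_{d-1}(X_\sigma^+)$ with $\pi_{d-1}(X_v^+)$. So all of the inclusions are bijections on $\pi_{d-1}$. After killing higher homotopy groups functorially, we have a diagram of homotopy equivalences over the $d$-connected complex $\Omega$. It follows that $\pi_{d-1}(X_v^+)$ injects into $\pi_{d-1}(\operatorname{hocolim}X_\sigma^+)$.

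Finally, $\operatorname{hocolim}X_\sigma$ is a $(d-2)$-connected cocompact free $G$-complex. As $G$ has type $F_d$, finitely many orbits of spheres kill its $\pi_{d-1}$. Each of these dies after we attach finitely many cells to the $X_\sigma$. Adding the corresponding spheres to $W_0$ makes $\operatorname{hocolim}X_\sigma^+$, and hence $X_W$, $(d-1)$-connected.
\end{proof}

\subsection{Raising heights}

The next lemma is a form of the basic theorem of \cite{BNS,BR,Renz,FGS}.

\begin{lemma}\label{lem:compress}
Let $X$ be a cocompact free $\Lambda$-complex, let $\theta:\Lambda\to H$ be a surjection onto a free abelian group of finite rank, and let $\pos:X\to H\otimes\R$ be an equivariant map. Suppose that for each nonzero $\xi\in\Hom(H,\R)$, the inclusion $X^{(d)}\to X$ is equivariantly homotopic to a self-map of $X^{(d)}$ that strictly increases $\xi\circ\pos$. Then $X^{(d)}$ is a bounded $(\ker\theta)$-complex.
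\end{lemma}

\begin{proof}
We work in $\bar X=X/\ker\theta$, where $\pos$ is proper, and fix a Euclidean norm. Iterating the homotopy for a unit $\xi$ gives maps $\Psi_t:\bar X^{(d)}\to\bar X$ for $t\ge0$. These move points by vectors $u$ with $|u|\le C(t+1)$ and $\eta(u)\ge ct-C$ for all $\eta$ near $\xi$, where $c>0$. Finitely many such neighborhoods $O_1,\dots,O_l$ cover the unit sphere; let $\Psi^1,\dots,\Psi^l$ be the corresponding homotopies.

Choose continuous $b_i:\bar X\to[0,1]$ that, outside a compact set, depend only on the direction $-\pos/|\pos|$ and are supported in $O_i$. Arrange that each direction has a neighborhood on which some $b_i$ equals $1$. For large $J$, let $R_i$ be the map $y\mapsto\Psi^i_{Jb_i(y)}(y)$, pushed into the $d$-skeleton, and let $R=R_l\cdots R_1$.

When $|\pos(y)|$ is large compared to $J$, the direction of $y$ barely changes as we apply the $R_i$. So each $R_i$ increases $|\pos|$ by at most a constant independent of $J$, and one of them decreases it by at least $cJ$ minus a constant. Hence $R$ decreases $|\pos|$ by at least $1$ outside a compact set. Moreover, $R$ is homotopic to the inclusion by a homotopy with tracks of bounded size. Iterating this homotopy, and stopping at time $|\pos(y)|$ at the point $y$, moves $\bar X^{(d)}$ into a compact set.
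\end{proof}

Suppose that $E\Lambda^{(d)}$ is cocompact. A \emph{height} for a character $\chi:\Lambda\to\R$ is a $\chi$-equivariant continuous function on $E\Lambda^{(d)}$. Call $\chi$ \emph{good} if some $\Lambda$-map from $E\Lambda^{(d)}$ to itself strictly increases a height. By iterating, we can make the increase as large as we like. So goodness is independent of the height. It is also invariant under automorphisms of $\Lambda$, since we can compose a high iterate with twisted maps on both sides.

\begin{corollary}\label{cor:bnsr}
If $\Lambda$ has type $F_d$, the group $\Lambda/K$ is free abelian, and all nonzero characters of $\Lambda/K$ are good, then $K$ has type $F_d$.
\end{corollary}

\begin{proof}
By compactness of the unit sphere, finitely many maps serve for all characters. Apply Lemma~\ref{lem:compress} to a cocompact subcomplex of $E\Lambda$ containing the $d$-skeleton and homotopies from these maps to the inclusion.
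\end{proof}

We will raise heights by sliding along commuting elements.

\begin{lemma}\label{lem:slide}
Let $\Lambda\le\Gamma$, and let $A$ be a cocompact free simplicial $\Lambda$-complex of dimension at most $d$. Suppose each vertex $a$ is assigned $\mu_a\in\Gamma$, so that $\mu_{\gamma a}=\gamma\mu_a\gamma^{-1}$ for $\gamma\in\Lambda$ and so that the elements assigned to adjacent vertices commute. Fix representatives for the orbits of simplices. There are a finite subcomplex $\cK\subset E\Gamma^{(d)}$ and $\Lambda$-maps $f_m:A\to E\Gamma^{(d)}$, for $m\ge1$, that take each representative $\{a_0,\dots,a_j\}$ into the union of the sets
\[ \mu_{a_0}^{m_0}\cdots\mu_{a_j}^{m_j}\cK\qquad(m_i\ge0,\quad m-d-1\le\textstyle\sum m_i\le m). \]
\end{lemma}

\begin{proof}
For a simplex $\alpha$ with vertex set $I$, the group $\Z^I$ acts freely on $\alpha\times\R^I$ by translation, and it acts on $E\Gamma$ through the $\mu_a$. By induction on dimension, choose $\Z^I$-maps $F_\alpha:\alpha\times\R^I\to E\Gamma$ that are compatible with faces and with the action of $\Lambda$. In barycentric coordinates set $f_m(y)=F_\alpha(y,my)$, and push this map into the $d$-skeleton. Since $\alpha\times[0,1]^I$ is compact, the lemma follows.
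\end{proof}

The commuting elements will be multitwists, supplied by the following connectivity result.

\begin{lemma}\label{lem:arcs}
Let $S$ be a compact connected surface with a base point in $\partial S$ and $k$ interior marked points. Let $I\subset\{1,\dots,k\}$. Consider collections of arcs from the base point to distinct marked points, disjoint away from the base point, up to isotopy. The poset of collections whose cardinality lies in $I$ is $(|I|-2)$-connected.
\end{lemma}

\begin{proof}
The complex of all collections is $(k-2)$-connected, even when several base points are allowed \cite[Proposition 7.2]{HW}. Its links are complexes of the same kind, so it is homotopy Cohen--Macaulay of dimension $k-1$. This property is preserved by rank selection \cite[Section 11]{Bjorner}.
\end{proof}

\section{Pushing an even disk}\label{sec:push}

In Sections~\ref{sec:push}--\ref{sec:bounded} we take $n=2g+1$ and write $G=PB_n$ and $N=\BI_n$.

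\subsection{Setup}

A \emph{system} is a union $\Delta$ of disjoint subdisks of $D$, each containing at least two marked points, up to isotopy. Let $G_\Delta\le G$ consist of the braids supported outside $\Delta$, and let $N_\Delta=N\cap G_\Delta$. If the disks contain $j_1,\dots,j_r$ marked points, set
\[ \ell(\Delta)=\textstyle\sum\lfloor j_i/2\rfloor\qquad\text{and}\qquad h(\Delta)=g-\ell(\Delta). \]
The \emph{odd objects} are the odd disks and the marked points outside $\Delta$; there are $2h(\Delta)+1$ of them. Let $H_\Delta\subset V$ be the image of the homology of the preimage of $D\setminus\Delta$. The radical of the form on $H_\Delta\otimes\Q$ is spanned by the boundary classes $c_i$ of the even disks, and the quotient has dimension $2h(\Delta)$.

If all disks of $\Delta$ are odd, then $G_\Delta\cong PB_{2h(\Delta)+1}\times\Z^r$. Each element acts by a sign on the homology over each disk, and the twist about that disk changes the sign. So in this case $N_\Delta$ is an extension of $\BI_{2h(\Delta)+1}$ by $\Z^r$.

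\begin{lemma}\label{lem:transvections}
For $v\in H_\Delta$, some nonzero power of $\tau_v$ is induced by an element of $G_\Delta$.
\end{lemma}

\begin{proof}
Choose a subdisk containing the odd objects and missing the even disks. Then $v$ is a rational combination of the $c_i$ and a class $w$, zero or primitive, carried by the part of this subdisk outside $\Delta$. A primitive $w$ is the class of an even curve there. Indeed, this is true modulo $2$, and the level $2$ group acts transitively on primitive vectors with a given reduction. Banding two of our even curves together gives even curves with classes $w\pm c_i$ and $c_i\pm c_j$, for some signs. The squares of all these classes span $\Sym^2$ of the isotropic space spanned by $w$ and the $c_i$. So a product of the corresponding twists induces a power of $\tau_v$.
\end{proof}

\p{Collapsing an even disk}
Now suppose that $C$ is an even disk of $\Delta$, and write $h=h(\Delta)$. Let $D'$ be $D$ with the points of $C$ unmarked, with double cover $\Sigma'$. Let $G_0$, $N_0$, and $H$ be the groups $G_{\Delta'}$, $N_{\Delta'}$, and $H_{\Delta'}$ for the system $\Delta'=\Delta\setminus C$ in $D'$.

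Collapse $C$ to a point $p$. By the Birman exact sequence, $G_\Delta/\ip{T_{\partial C}}$ is the semidirect product of $G_0$ with the free group of loops that avoid $\Delta'$ and the marked points. Here $G_0$ fixes an arc from $\partial D'$ to $p$. Lift this arc to a path $\alpha$ from $\partial\Sigma'$ to a point $\tilde p$, and let $\pi$ be the index two subgroup of loops that lift to loops. Define
\[ \widehat\Lambda=\pi\rtimes G_0,\qquad\Lambda=\pi\rtimes N_0,\qquad\theta(\gamma)=[\gamma\alpha-\alpha]\in H\quad(\gamma\in\widehat\Lambda). \]
We have $\theta(\gamma\gamma')=\theta(\gamma)+\gamma\theta(\gamma')$, so $\theta$ restricts to a surjective homomorphism $\Lambda\to H$.

\begin{lemma}\label{lem:collapse}
Collapsing $C$ maps $N_\Delta$ isomorphically onto the kernel of $\theta:\Lambda\to H$.
\end{lemma}

\begin{proof}
Let $c\in V$ be the class of a lift of $\partial C$. Then $c^\perp$ is spanned by the homology over $C$ and the homology over $D\setminus C$. The latter is the homology of the closed surface obtained from $\Sigma'$, punctured at $\tilde p$ and $\iota\tilde p$. By duality, $f\in G_\Delta$ acts trivially on it exactly when $f$ acts trivially on the homology relative to these two points. This says that the image of $f$ lies in $\Lambda$ and is killed by $\theta$. In that case the lift of $f$ is the identity over $C$, so $f$ fixes $c^\perp$ pointwise. It therefore acts on $V$ by a power of $\tau_c$, which is even because $f$ is pure. Since $T_{\partial C}$ acts by $\tau_c^2$, exactly one element of $f\ip{T_{\partial C}}$ lies in $N$.
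\end{proof}

\p{The statement}
Suppose that $N_0$ has type $F_{d-1}$, and choose $EN_0$ so that its $(d-1)$-skeleton $B$ is cocompact. Let $\mathcal T$ be the Cayley tree of $\pi$. There is a model $X$ for $E\Lambda$, mapping to $EN_0$, that is built by attaching a copy of $e\times\mathcal T$ along $\partial e\times\mathcal T$ for each cell $e$ of $EN_0$; see \cite[Sections 6.1 and 7.1]{Geoghegan}. Let $Z$ be the preimage of $B$. It is a cocompact $\Lambda$-complex of dimension $d$, and $Z\to B$ is a homotopy equivalence. The $d$-cells of $X$ outside $Z$ have the form $e\times v$ with $v$ a vertex; we call them \emph{horizontal}. They may form infinitely many orbits.

\begin{proposition}\label{prop:push}
If $1\le d\le h-1$ and $N_0$ has type $F_{d-1}$, then $Z$ is a bounded $N_\Delta$-complex.
\end{proposition}

\begin{corollary}\label{cor:push}
If $0\le d\le h-1$ and $N_0$ has type $F_{d-1}$, then $N_\Delta$ is $d$-finite over the image of any section of $N_\Delta\to N_0$. Consequently, if $\BI_{2h+1}$ has type $F_{h-2}$, then so does $N_\Delta$ for every system with $h(\Delta)=h$, in any disk with an odd number of marked points.
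\end{corollary}

\begin{proof}
The case $d=0$ is trivial. Otherwise, the section makes $Z\to B$ an $N_0$-equivariant homotopy equivalence. Use an equivariant inverse to glue the $N_\Delta$-translates of $EN_0^{(d)}$ to $Z$ along mapping cylinders. The result is $(d-1)$-connected, so $BN_\Delta^{(d)}\to BN_\Delta$ factors through its quotient up to homotopy. This quotient consists of $Z/N_\Delta$ and $BN_0^{(d)}$, joined by a finite cylinder, so the first claim follows from Proposition~\ref{prop:push}. The second follows by induction on the number of even disks.
\end{proof}

\subsection{Heights and cost}

Fix a norm on $H\otimes\R$, and assign positions $\pos(\sigma)\in H$ to the cells of $X^{(d)}$, equivariantly for $\theta$. Set $C_\sigma=0$ for the cells of $Z$. For a horizontal cell $\sigma=e\times v$, choose $C_\sigma$, depending only on the orbit, so that every cell meeting $\partial e\times\epsilon$, for $\epsilon$ an edge at $v$, has position within $C_\sigma$ of $\pos(\sigma)$. For nonzero $\xi\in\Hom(H,\R)$ and $y$ in the open cell $\sigma$, define
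\[ \hgt_\xi(y)=\xi(\pos(\sigma))-C_\sigma\|\xi\|. \]
The correction term lets us ignore the horizontal cells.

\begin{lemma}\label{lem:extend}
Let $X'\supset Z$ be the preimage of an invariant subcomplex of $EN_0$, and let $\gamma\in G_0$. Let $f:X'\to X$ be a $\gamma$-map that preserves $d$-skeleta and satisfies $\hgt_\xi\circ f\ge\hgt_{\xi\circ\gamma}+a$ on $Z$. Then $f|X'^{(d)}$ is equivariantly homotopic, rel $Z$ and within $f(X')$, to a map into $X^{(d)}$ that satisfies this inequality everywhere.
\end{lemma}

\begin{proof}
Given a horizontal cell $e\times v$, choose an edge path from $v$ to a vertex $v'$ along which $(\xi\circ\gamma)(\pos)$ increases. The cell is homotopic rel boundary to the union of $\partial e\times[v,v']$ and $e\times v'$. The first piece lies in $Z$ and is no lower than $e\times v$. The image of the second piece is as high as we like if the path is long. Do this for one cell in each orbit.
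\end{proof}

In this section we call $\xi$ \emph{good} if there is a $\Lambda$-map $Z\to X^{(d)}$ that strictly increases $\hgt_\xi$. As $Z$ is cocompact, the good $\xi$ form an open cone. By Lemma~\ref{lem:extend}, such a map extends to $X^{(d)}$ and can be iterated.

Fix a finite symmetric generating set for $G_0$. For each generator $s$, choose a cellular $s$-map of $X$ and apply Lemma~\ref{lem:extend}. We obtain a constant $C_0$ such that for every $\xi$ there is an $s$-map $\phi:X^{(d)}\to X^{(d)}$ with
\begin{equation}\label{eq:generator}
\hgt_\xi\circ\phi\ge\hgt_{\xi\circ s}-C_0\|\xi\|.
\end{equation}
Composing a high iterate with such maps on both sides shows that the set of good $\xi$ is $G_0$-invariant.

We will prove by induction on $d$ that every $\xi$ is good. So we may assume the following, which is clear for $d=1$.
\begin{equation}\label{eq:induction}
\text{For each $\xi\ne0$, some $\Lambda$-map from $X^{(d-1)}$ to itself strictly increases $\hgt_\xi$.}
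\end{equation}

Now fix a nonzero functional of the form $\xi=\ip{\,\cdot\,,x}$ with $x\in H$. Let $\Gamma$ be its stabilizer in $\widehat\Lambda$. Then $\chi=\xi\circ\theta$ is a homomorphism on $\Gamma$. Define the \emph{cost} of $\gamma\in\Gamma$ by
\[ \lambda(\gamma)=\min\sum_{i=0}^{l-1}\|\xi\circ s_1\cdots s_i\|, \]
where the minimum is over words $s_1\cdots s_l$ that have the same image as $\gamma$ in $G_0/N_0$. Cost is subadditive and depends only on this image. By \eqref{eq:generator}, there is a $\gamma$-map $\phi_\gamma$ of $X^{(d)}$ with
\begin{equation}\label{eq:cost}
\hgt_\xi\circ\phi_\gamma\ge\hgt_\xi+\chi(\gamma)-C_0\lambda(\gamma).
\end{equation}

\begin{lemma}\label{lem:cheap}
If $v\in H$ and $\xi(v)=0$, then $\lambda(\tau_v^{km})=o(m)$ for some $k\ge1$.
\end{lemma}

\begin{proof}
Since $h\ge2$, we can find $z,y\in H$ with $\xi(z)=\ip{z,v}=\ip{y,v}=0$ and $\ip{z,y}\ne0$. By Lemma~\ref{lem:transvections}, there is a $k$ such that $\tau_v^k$, $\tau_z^k$, and $u=(\tau_{y+v}\tau_y^{-1}\tau_v^{-1})^k$ lie in $G_0/N_0$. We have $u^j(z)=z+jbv$, where $b=k\ip{z,y}$, and so
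\[ u^{\pm j}\tau_z^{kj}u^{\mp j}=\tau_{z\pm jbv}^{kj}. \]
For $|i|\le j$, the functional $\xi\circ u^i=\xi+ik\,\xi(y)\ip{\,\cdot\,,v}$ has norm $O(j)$ and is fixed by $\tau_z$. So the words on the left have cost $O(j^2)$. The identity
\[ \tau_{z+jbv}^{kj}\,\tau_{z-jbv}^{kj}\,\tau_z^{-2kj}=\tau_v^{2kb^2j^3} \]
shows that the right-hand side also has cost $O(j^2)$. The lemma follows by subadditivity.
\end{proof}

The next lemma carries a construction made for $\Gamma$ back to $\Lambda$, at a loss controlled by cost.

\begin{lemma}\label{lem:retract}
Let $\cK$ be a finite subcomplex of $E\Gamma^{(d)}$. There is a constant $C_1$ such that every $\Lambda$-cocompact subcomplex $Y\subset\Gamma\cK$ has a $\Lambda$-map $r:Y\to X^{(d)}$ with
\[ \hgt_\xi(r(y))\ge\chi(\gamma)-C_1(1+\lambda(\gamma))\qquad(\gamma\in\Gamma,\ y\in Y\cap\gamma\cK). \]
\end{lemma}

\begin{proof}
Fix a cellular $\Lambda$-map $r_0:E\Gamma\to X$. Say that a map from a locally finite complex to $E\Gamma^{(d)}$ \emph{escapes} if its image lies in a $\Lambda$-cocompact subcomplex and $\hgt_\xi\circ r_0$ tends to $+\infty$ at infinity. This property is preserved by $\Gamma$.

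We first construct a cellular $\Gamma$-equivariant homotopy $c_t:(\Gamma\cK)^{(d-1)}\to E\Gamma$, for $t\ge0$, that starts at the inclusion and escapes on $\sigma\times[0,\infty)$ for each closed cell $\sigma$. Suppose that it is defined on $\partial\sigma$. Together with $\sigma$, it gives an escaping map from $\R^{\dim\sigma}$ to the $(d-1)$-skeleton. Homotope this map through $r_0$, and then iterate a homotopy from the identity to the map in \eqref{eq:induction}. The result is an escaping extension to $\R^{\dim\sigma}\times[0,\infty)$. This half-space is homeomorphic to $\sigma\times[0,\infty)$, so $c_t$ extends over $\sigma$.

On $Y^{(d-1)}$ set $r=r_0c_J$, for a large integer $J$. Now consider a $d$-cell $\gamma\sigma$ of $Y$ with $\sigma\subset\cK$. The disk
\[ b=r_0\big(\sigma\cup c_{[0,J]}(\partial\sigma)\big) \]
has height bounded below, independently of $J$ and $Y$. By \eqref{eq:cost}, the disk $\phi_\gamma(b)$ satisfies the required estimate. Its boundary is $\phi_\gamma r_0c_J(\partial\sigma)$, and we need to fill $r_0\gamma c_J(\partial\sigma)$. The $\gamma$-maps $\phi_\gamma r_0$ and $r_0\gamma$ are equivariantly homotopic in $X^{(d)}$ on the $(d-1)$-skeleton. On a $\Lambda$-cocompact subcomplex, this homotopy changes heights by a bounded amount. So the two spheres are homotopic at a height that tends to infinity with $J$. Since $Y$ has finitely many orbits of cells, one $J$ works for all of them.
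\end{proof}

\subsection{The proof of Proposition~\ref{prop:push}}

\step{1} Some $\xi$ is good.

\medskip

Cap off $D'$ to a sphere, and treat the cap as one more odd object. Regard the $2h+2$ odd objects as marked points, and remove the even disks and a small disk around $p$. Call the resulting surface $S$, and put the base point on the boundary component around $p$. A trivialization of the tangent bundle of $D'$ lifts $\Lambda$ to the mapping class group of $S$. By Lemma~\ref{lem:arcs}, the poset $\cQ$ of collections of $2,4,\dots,2h$ arcs is $(h-2)$-connected.

A chain in $\cQ$ has nested regular neighborhoods, and these cut $S$ into at least two strips. Each strip contains a positive even number of odd objects. The boundaries of the strips, pushed inward, are even curves $y_0,\dots,y_j$. Together they bound a region $R\subset D'\setminus\Delta'$ that contains $p$ and no other marked point. The curves of a chain are disjoint from those of any subchain.

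Let $\tilde R$ be the lift of $R$ containing $\tilde p$, and use its boundary to lift and orient the $y_i$. Then $\sum y_i=0$ in $H$. No $y_i$ lies in the radical, since each has odd objects on both sides.

Choose a $\Lambda$-map from $Z$ to a cocompact free simplicial complex $A$ of dimension at most $d$. Since $d\le h-1$, after subdividing $A$ there is a simplicial $\Lambda$-map from $A$ to the barycentric subdivision of $|\cQ|$. So each vertex $a$ of $A$ determines curves $y_i$ as above. As $\Lambda$ acts trivially on $H$, only finitely many classes $y_i$ occur. Choose $\xi=\ip{\,\cdot\,,x}$ nonzero on all of them, let $M$ be a nonzero common multiple of the values, and set
\[ \mu_a=\prod_iT_{y_i}^{M/\xi(y_i)}\in\widehat\Lambda. \]
These elements satisfy the hypotheses of Lemma~\ref{lem:slide}. We need three more properties.

First, $\mu_a\in\Gamma$, since $\xi(\mu_au)-\xi(u)=2M\ip{u,\sum y_i}=0$. Second, the path $\alpha$ starts outside $\tilde R\cup\iota\tilde R$ and ends in $\tilde R$, so
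\[ \chi(\mu_a)=M\,\ip{\alpha,\partial\tilde R-\iota\partial\tilde R}=\pm M, \]
with a sign that does not depend on $a$. We choose the sign of $M$ to make this positive. Third, $\mu_a$ acts on homology through the symmetric tensor $2M\sum y_i\otimes y_i/\xi(y_i)$, whose contraction with $\xi$ is zero. This tensor is therefore a rational combination of squares of pairwise orthogonal vectors in $\ker\xi$. By Lemma~\ref{lem:cheap}, we have $\lambda(\mu_a^m)=o(m)$.

Let $f_m$ and $\cK$ be as in Lemma~\ref{lem:slide}, and apply Lemma~\ref{lem:retract} to a $\Lambda$-cocompact subcomplex containing $f_m(A)$. The composite
\[ Z\longrightarrow A\stackrel{f_m}{\longrightarrow}Y\stackrel{r}{\longrightarrow}X^{(d)} \]
raises $\hgt_\xi$ by at least $|M|m-o(m)$. So $\xi$ is good.

\step{2} Every nonzero $\eta\in\Hom(H,\R)$ is good.

\medskip

By openness, there is a $v\in H$ such that $\ip{\,\cdot\,,v}$ is good and $\eta(v)\ne0$. We have $\eta\circ\tau_v^m=\eta+m\,\eta(v)\ip{\,\cdot\,,v}$, which is good when $m\,\eta(v)$ is large and positive. By Lemma~\ref{lem:transvections} and $G_0$-invariance, $\eta$ is good. This completes the induction on $d$.

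\step{3} The complex $Z$ is bounded.

\medskip

By compactness, finitely many maps $Z\to X^{(d)}$ serve for all $\eta$. Choose homotopies from them to the inclusion. These lie in the preimage $X'$ of a cocompact subcomplex of $EN_0$. By homotopy extension and Lemma~\ref{lem:extend}, for each $\eta$ the inclusion $X'^{(d)}\to X'$ is equivariantly homotopic to a self-map of $X'^{(d)}$ that strictly increases $\hgt_\eta$. A high iterate satisfies the hypothesis of Lemma~\ref{lem:compress}. By Lemma~\ref{lem:collapse}, the $N_\Delta$-complex $X'^{(d)}$ is bounded, and hence so is $Z$. \qed

\section{Adjoining a transvection}\label{sec:trans}

Throughout this section we assume that $1\le d\le g-2$ and that $\BI_{2h+1}$ has type $F_{h-2}$ for $2\le h<g$. Our goal is the following.

\begin{proposition}\label{prop:trans}
Let $f\in G$ induce $\tau_x^{\pm2}$, where $x\in V$ is primitive, and let $\Gamma=\ip{N,f}$. Every cocompact free $\Gamma$-complex of dimension at most $d$ is bounded as an $N$-complex.
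\end{proposition}

\subsection{Setup}

Let $\cP$ be the poset of nonempty systems, ordered by inclusion. If the disks of $\Delta$ contain $j_1,\dots,j_r$ marked points, set $\ind\Delta=\sum(j_i-1)-1$. This function is strictly increasing on $\cP$. We have $\ind\Delta\ge\ell(\Delta)-1$, with equality exactly when all $j_i=2$.

\begin{lemma}\label{lem:link}
The poset $\cP_{<\Delta}$ is $(\ind\Delta-2)$-connected.
\end{lemma}

\begin{proof}
Send a multicurve to the union of the disks bounded by its components. The fibers of this poset map are cones. So $\cP_{<\Delta}$ is homotopy equivalent to the complex of multicurves in $\Delta$ that omit some component of $\partial\Delta$. This is the join of $S^{r-2}$ with the curve complexes of the disks, which are $(j_i-4)$-connected by Harer \cite{Harer}.
\end{proof}

Let $N\le\Gamma\le G$. A $\Gamma$-complex $A$ is \emph{admissible} if its cells are equivariantly labeled by elements of $\cP$ so that a cell labeled $\Delta$
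\begin{enumerate}\setlength{\itemsep}{0ex}
\item has dimension at least $\ind\Delta$,
\item has stabilizer $\Gamma\cap G_\Delta$, which fixes it pointwise, and
\item is attached to cells with labels at most $\Delta$.
\end{enumerate}
For a downward closed subset $\cQ\subset\cP$, let $A_\cQ$ be the subcomplex of cells labeled in $\cQ$. Note that $\Gamma\cap G_\Delta$ fixes $A_{\le\Delta}$ pointwise. If $A_{\le\Delta}$ is contractible for all $\Delta\in\cQ$, then $A_\cQ\simeq|\cQ|$, compatibly with inclusions of such subsets.

\begin{lemma}\label{lem:complete}
Let $\cQ\subset\cP$ be downward closed and $\Gamma$-invariant. Every admissible $\Gamma$-complex labeled in $\cQ$ embeds in one, say $A$, such that $A_{\le\Delta}$ is contractible for all $\Delta\in\cQ$.
\end{lemma}

\begin{proof}
Use induction on $\ind\Delta$. By Lemma~\ref{lem:link}, the complex $A_{<\Delta}\simeq|\cP_{<\Delta}|$ is $(\ind\Delta-2)$-connected, and hence so is $A_{\le\Delta}$. We can therefore make it contractible by attaching orbits of cells of dimension at least $\ind\Delta$, with label $\Delta$ and stabilizer $\Gamma\cap G_\Delta$.
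\end{proof}

\subsection{Admissible complexes are bounded}

We begin with the vertices. The group $N_C$ in the next lemma need not have type $F_d$.

\begin{lemma}\label{lem:vertex}
If $C$ is a disk containing two marked points, then the discrete $N$-complex $N/N_C$ is $d$-bounded.
\end{lemma}

\begin{proof}
Use the notation of Section~\ref{sec:push} with $\Delta=C$, so that $G_0=PB_{2g-1}$ and $N_0=\BI_{2g-1}$. Proposition~\ref{prop:push} gives an $N_C$-map $\kappa:Z\to EB_n$ with image in an $N$-cocompact subcomplex.

Join $C$ by disjoint arcs to the marked points $q$ outside it, and let $D_q$ be a regular neighborhood of $C$ and the arc to $q$. Forgetting the points of $C$ identifies $G_{D_q}$ with $G_0\times\ip{T_{\partial D_q}}$. The action of $G_0$ on the homology over $D_q$ is by a sign, which lifts to a homomorphism $G_0\to\Z$. After correcting by powers of $T_{\partial D_q}$, we obtain a section $s_q:G_0\to G_{D_q}$ for which the sign is trivial. Then $s_q(N_0)\subset N_C$. Let $i_q:B\to EB_n$ be the composite of $\kappa$ with an $s_q$-equivariant homotopy inverse of $Z\to B$.

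For maps $B\to EB_n$, write $i\sim i'$ if they are homotopic, not necessarily equivariantly, inside an $N$-cocompact subcomplex. The group $B_n$ preserves this relation. Two maps that are equivariant for the same homomorphism $N_0\to N$ are related, since $B$ is cocompact. All of the $i_q$ are related, since they are homotopic in $\kappa(Z)$. The braids supported in $D_q$ centralize $s_q(N_0)$, so they fix the class of $i_q$. As $q$ varies, these braids generate $B_n$. Fixing $i=i_q$ and $s=s_q$, we conclude that $b\circ i\sim i$ for all $b\in B_n$.

If $\phi$ is a $\gamma$-map of $B$ with $\gamma\in G_0$, then $i\circ\phi\sim s(\gamma)\circ i\sim i$. Apply Lemma~\ref{lem:generate} to $N_0\le G_0$; the quotient is arithmetic, so it has type $F_{d+1}$ \cite{BS}. A single $N$-cocompact subcomplex contains homotopies $i\phi_j\simeq i$ and nullhomotopies of the spheres in $i(W_0)$. All spheres in $i\phi_{j_1}\cdots\phi_{j_l}(W_0)$ are then nullhomotopic in it. So $i$ extends equivariantly over a model for $EN_0^{(d)}$, with image in this subcomplex. Thus $N/s(N_0)$ is $d$-bounded. Now apply Corollary~\ref{cor:push} and Lemma~\ref{lem:attach}(1).
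\end{proof}

\begin{lemma}\label{lem:admissible}
Every cocompact admissible $N$-complex $A$ is $d$-bounded.
\end{lemma}

\begin{proof}
Call a $p$-cell labeled $\Delta$ \emph{critical} if $p=\ell(\Delta)-1$. Then $\Delta$ consists of $p+1$ disks with two marked points each. For any other cell, $d-p\le h(\Delta)-2$, so its stabilizer has type $F_{d-p}$ by Corollary~\ref{cor:push}. By Lemma~\ref{lem:attach}(2), attaching noncritical cells preserves $d$-boundedness.

We induct on the largest dimension $p$ of a critical cell. We may assume that $p\le d$ and that $A$ has dimension $p$. The case $p=0$ follows from Lemma~\ref{lem:vertex}, so let $p\ge1$. Enlarge $A$ to $A^+$ using Lemma~\ref{lem:complete} with $\cQ=\cP$.

Consider a critical $p$-cell with label $\Delta=C\cup C'\cup\Delta_0$, where $C$ and $C'$ are two of the disks. Band $C$ and $C'$ together, avoiding $\Delta_0$, to get a disk $C^+$. Set $\Delta^+=C^+\cup\Delta_0$, and let
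\[ \cQ=\{\Theta\in\cP\mid\Theta\le\Delta^+,\ \ell(\Theta)\le p\}. \]
We claim that $|\cP_{<\Delta}|$ is nullhomotopic in $|\cQ|$. In $C^+$, choose a disk $C''$ containing one marked point of $C$ and one of $C'$, and disks $D_1$ and $D_2$ with three marked points, so that
\[ C<D_1>C''<D_2>C'. \]
Call this contractible poset $I$. Let $\cQ_1$ consist of the nonempty unions of an element of $I\cup\{\emptyset\}$ with a subset of the disks of $\Delta_0$. Let $\cQ_2$ consist of the nonempty unions of a possibly empty system in $C^+$ with a proper subset of the disks of $\Delta_0$. Both lie in $\cQ$, and $|\cQ_1|\cup|\cQ_2|$ contains $|\cP_{<\Delta}|$. If $p=1$, then $\cQ_1=I$ and $\cQ_2$ is empty. If $p>1$, each of $\cQ_1$, $\cQ_2$, and $\cQ_1\cap\cQ_2$ is a join with a contractible factor, namely $I$ or $\cP_{\le C^+}$. So the union is contractible, proving the claim.

Our cell is attached to $A^+_{<\Delta}$. By the claim, its attaching map is nullhomotopic in the $p$-skeleton of $A^+_\cQ$. This subcomplex is fixed by $N_{\Delta^+}$ and has no critical $p$-cells. Let $A_1$ be obtained from $A$ by deleting the critical $p$-cells and adding, for each orbit of them, the orbit of a finite subcomplex carrying such a nullhomotopy. By induction, $A_1$ is $d$-bounded.

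Now reattach the critical cells one orbit at a time. If we attach the orbit with the smaller stabilizer $N_{\Delta^+}$, the nullhomotopy gives an equivariant retraction, so $d$-boundedness is preserved. Let $N_\Delta\to N_0$ be the map that forgets the points of $C'$. It takes $N_{\Delta^+}$ isomorphically onto $N_0$: by Lemma~\ref{lem:collapse}, collapsing $C^+$ and collapsing $C$ identify these two groups with the same group. Since $d-p\le h(\Delta)-1$, Corollary~\ref{cor:push} says that $N_\Delta$ is $(d-p)$-finite over $N_{\Delta^+}$. By Lemma~\ref{lem:attach}(1), we may attach the orbit with stabilizer $N_\Delta$ instead. The final complex is $d$-bounded and contains $A$.
\end{proof}

\subsection{The proof of Proposition~\ref{prop:trans}}

Let $\cP_x=\{\Delta\in\cP\mid x\in H_\Delta\otimes\Q\}$. This set is downward closed and $\Gamma$-invariant. Lemma~\ref{lem:complete}, applied to the empty complex, gives an admissible $\Gamma$-complex $A$ labeled in $\cP_x$ with all $A_{\le\Delta}$ contractible.

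We use the complex of symmetric cycles $\mathcal{SB}_x$, a variant of the complex of Bestvina--Bux--Margalit \cite{BBM}. It is a contractible $\Gamma$-complex \cite[Theorem 2.1]{BCM}. Each cell corresponds to a nonempty multicurve in $D$, made of even curves whose classes span a subspace containing $x$. Faces correspond to sub-multicurves. The disk bounded by an innermost curve lies in $\cP_x$, since all of the curves lie outside it.

For a cell $\beta$, let $\Delta(\beta)\in\cP_x$ be the union of all disks in $\cP_x$ that are bounded by its curves. This assignment is equivariant and order-preserving. The contractible carriers $A_{\le\Delta(\beta)}$ then give a $\Gamma$-map from the contractible free complex $E\Gamma\times\mathcal{SB}_x$ to $A$.

It follows that a cocompact free $\Gamma$-complex of dimension at most $d$ maps equivariantly to a $\Gamma$-cocompact subcomplex $A'\subset A$. By Lemma~\ref{lem:transvections}, each cell stabilizer has nontrivial image in $\Gamma/N\cong\Z$. So $A'$ is a cocompact admissible $N$-complex, and Lemma~\ref{lem:admissible} completes the proof. \qed

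\section{Bounded generation}\label{sec:bounded}

\begin{proposition}\label{prop:top}
For $g\ge2$, the groups $\BI_{2g+1}$ and $\BI_{2g+2}$ have type $F_{g-2}$.
\end{proposition}

The even case follows from the odd one. Indeed, if $C\subset D_{2g+3}$ contains two marked points, then $N_C\cong\BI_{2g+2}\times\Z$, and Corollary~\ref{cor:push} applies. For the odd case we induct on $g$ and then on $d$. So we assume the hypotheses of Section~\ref{sec:trans} and that $N$ has type $F_{d-1}$, and we prove that $N$ has type $F_d$. Note that $g\ge3$.

\subsection{Tame families}

Fix $X$ as in Lemma~\ref{lem:generate}. A set of spheres is \emph{small} if some finite set kills it. Equivalently, its members all become nullhomotopic under an $N$-map from $X$ to a cocompact free $N$-complex. A family of twisted self-maps of $X$ is \emph{tame} if the images of any finite set of spheres under all its members form a small set. A tame family takes small sets to small sets. So the composites of a bounded number of maps from tame families again form a tame family.

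\begin{lemma}\label{lem:tame}
If $\gamma\in G$ induces a product of commuting elements $\tau_{x_i}^{\pm2}$ with each $x_i$ primitive, then the powers of any $\gamma$-map $\phi:X\to X$ form a tame family.
\end{lemma}

\begin{proof}
Suppose first that there is one factor. We may take $\phi$ cellular: replacing it by another $\gamma$-map is the case $k=1$ of the next paragraph. Let $W$ be finite and let $\Gamma=\ip{N,\gamma}$. Form a cocompact free $\Gamma$-complex of dimension $d$ from the translates $\gamma^jX_W$, using mapping cylinders that join $\gamma y$ to $\phi(y)$ for $y\in X$. In this complex $\phi^j(z)$ is homotopic to $\gamma^jz$, and so is nullhomotopic, for all $z\in W$ and $j\ge0$. Proposition~\ref{prop:trans} shows that these spheres form a small set.

In general, choose cellular maps $\phi_1,\dots,\phi_k$ for the factors. There is a finite $W$ such that, in $X_W$ and up to translation by $N$, we have $\phi\simeq\phi_1\cdots\phi_k$ and $\phi_i\phi_j\simeq\phi_j\phi_i$. The images of $W$ under all maps $\phi_1^{j_1}\cdots\phi_k^{j_k}$ are killed by some finite $W'$. Commuting the factors one at a time shows that, up to translation, $\phi_1^j\cdots\phi_k^j\phi\simeq\phi_1^{j+1}\cdots\phi_k^{j+1}$ in $X_{W'}$. So $\phi^j$ is homotopic in $X_{W'}$ to a translate of $\phi_1^j\cdots\phi_k^j$ for every $j$, and the lemma follows.
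\end{proof}

\subsection{Words in the symplectic group}

A \emph{letter} is an elementary root matrix $x_\alpha(\pm1)\in\Sp_{2g}(\Z)$. The square of a letter, and any conjugate of it, is a product of at most three commuting elements $\tau_x^{\pm2}$ with $x$ primitive. A word has \emph{width} at most $m$ if it is a concatenation of at most $m$ powers of letters. We use two theorems.
\begin{enumerate}\setlength{\itemsep}{0ex}
\item (Tavgen \cite{Tavgen}) There is an $m_0$ such that each $q\in\Sp_{2g}(\Z)$ is represented by a word $\sigma(q)$ of width at most $m_0$. We take $\sigma(1)$ empty.
\item (Lavrenov \cite{Lavrenov}) For $g\ge3$ and any commutative ring $R$, the kernel of the map from the symplectic Steinberg group over $R$ to $\Sp_{2g}(R)$ is central.
\end{enumerate}
Let $\mathcal R$ be the set of words of length at most $20$ that represent $1$. Write $w\approx_mw'$ if we can pass from $w$ to $w'$ by inserting and deleting elements of $\mathcal R$, through words of width at most $m$.

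\begin{lemma}\label{lem:commute}
For each $L$ there is an $m$ such that $cc'\approx_mc'c$ for all words $c$ and $c'$ of width at most $L$ that represent $1$.
\end{lemma}

\begin{proof}
First, there is an $m'$ such that the two sides of each Steinberg relation over $\Z$ are related by $\approx_{m'}$. Indeed, such a relation involves at most four roots $\alpha_1,\alpha_2,\dots$, which we order so that commutators involve only later roots. A word of bounded width in these roots can be put into its unique normal form through words of bounded width, by induction on the number of roots. Move the $\alpha_1$-letters to the left one letter and one interchange at a time. After each interchange, use the inductive hypothesis to normalize the block of letters that has been passed, together with the new commutator terms.

Now fix the sequences of roots that occur in $c$ and $c'$; there are finitely many possibilities. Let $R$ be the polynomial ring on their exponents, modulo the equations saying that both words are trivial in $\Sp_{2g}$. By Lavrenov's theorem, the two universal words commute in the Steinberg group over $R$. This equality follows from finitely many applications of the Steinberg relations. Specialize this fixed derivation along homomorphisms $R\to\Z$ and apply the first paragraph.
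\end{proof}

\subsection{The proof of Proposition~\ref{prop:top}}

Let $Q=\Sp_{2g}(\Z)[2]$, and choose coset representatives for $Q$ in $\Sp_{2g}(\Z)$ that include $1$. For a representative $k$ and a letter $s$, write $ks=qk'$ with $q\in Q$ and $k'$ a representative. Choose a $\gamma$-map $\phi_{k,s}$ of $X$, for some $\gamma\in G$ that induces $q$. Reading a word $w$ from left to right, starting at $k$, defines a composite $\phi_{k,w}$. Put $\phi_w=\phi_{1,w}$. If $u$ represents an element of $Q$, then $\phi_{uw}=\phi_u\phi_w$.

By Lemma~\ref{lem:generate}, there is a finite $W_0$ such that the sets $\phi_w(W_0)$ together kill every sphere. Enlarge $W_0$ so that each $\phi_{k,\rho}$ with $\rho\in\mathcal R$ is equivariantly homotopic in $X_{W_0}$ to a translation by an element of $N$. It suffices to find one finite set that kills all of the $\phi_w(W_0)$.

Let $\mathcal C$ be the set of words $c(q,s)=\sigma(q)\,s\,\sigma(qs)^{-1}$. Take $m\ge5m_0+2$ as in Lemma~\ref{lem:commute} for $L=2m_0+1$. Let $W(m)$ be the union of the $\phi_w(W_0)$ over all words of width at most $m$. Since $\phi_{k,s^{2j}}=\phi_{k,ss}^j$, Lemma~\ref{lem:tame} shows that $W(m)$ is small. So there is a finite set $\Omega$ of words, closed under taking prefixes, such that
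\[ W^*=\bigcup_{w\in\Omega}\phi_w(W_0) \]
kills $W(m)$. Let $\mathcal C_0$ be the finite set of words $c(\bar w,s)$ with $ws\in\Omega$, where $\bar w$ denotes the element represented by $w$. Choose a finite $W_1\supset W^*$ such that each $\phi_c$ with $c\in\mathcal C_0$ is equivariantly homotopic in $X_{W_1}$ to a translation.

For words with $\bar w=\bar w'$, write $w\sim w'$ if $\phi_w$ is equivariantly homotopic in $X_{W_1}$ to a translate of $\phi_{w'}$. This relation is preserved by appending letters on the right. Call a word $u$ with $\bar u=1$ \emph{stable} if
\begin{enumerate}\setlength{\itemsep}{0ex}
\item $W_1$ kills $\phi_u(W^*)$, and
\item $uc'\sim u$ for all $c'\in\mathcal C_0$.
\end{enumerate}
The empty word is stable. If $u$ is stable, then $W_1$ kills $\phi_u(W(m))$. Hence $w\approx_mw'$ implies $uw\sim uw'$.

We claim that $uc$ is stable whenever $u$ is stable and $c\in\mathcal C$. For $c'\in\mathcal C_0$, Lemma~\ref{lem:commute} gives $ucc'\sim uc'c\sim uc$, which is (2). Next, if $ws\in\Omega$, then
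\[ uc\,\sigma(\bar w)\,s\ \sim\ uc\,c(\bar w,s)\,\sigma(\bar ws)\ \sim\ uc\,\sigma(\bar ws). \]
By induction on length, $ucw\sim uc\,\sigma(\bar w)$ for all $w\in\Omega$. Since $c\,\sigma(\bar w)$ has width at most $m$, the set $W_1$ kills $\phi_{ucw}(W_0)$. This is (1), and the claim follows.

If $u$ is stable, then $u\,\sigma(q)\,s\sim u\,c(q,s)\,\sigma(qs)$. By the claim and induction on length, every word $w$ satisfies $w\sim u\,\sigma(\bar w)$ for some stable $u$. So $W_1$ kills $\phi_w(W_0)$. Thus the cocompact complex $X_{W_1}$ is $(d-1)$-connected, and $N$ has type $F_d$. \qed

\section{The proof of the Main Proposition and its consequences}\label{sec:proof}

From now on $n\ge5$ is arbitrary, $g=\lfloor(n-1)/2\rfloor$, and $N=\BI_n$.

\begin{proof}[Proof of Proposition~\ref{prop:main}]
We may assume that $d=g-2$ is positive. By Proposition~\ref{prop:top}, the group $N$ has type $F_d$. Let $K_c$ be the preimage in $N$ of the $c$th term of the rational lower central series of $N/K$. So $K_1=N$, each $K_c/K_{c+1}$ is free abelian of finite rank and central in $N/K_{c+1}$, and $K$ has finite index in $K_c$ for large $c$. By Corollary~\ref{cor:bnsr} and induction on $c$, it suffices to show that each nonzero character $\chi$ of $K_c/K_{c+1}$ is good, given that $K_c$ has type $F_d$.

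\step{1} The case $c=1$.

\medskip

By Lemma~\ref{lem:arcs}, the poset of collections of $3,5,\dots,2g-1$ arcs from a point of $\partial D$ to marked points is $(g-3)$-connected. A regular neighborhood of such a collection is bounded by an odd curve, and nested collections give disjoint curves. We therefore obtain an $N$-map from $EN^{(d)}$ to a cocompact free simplicial complex $A$ of dimension at most $d$, together with an equivariant assignment of odd curves $y_a$ to the vertices of $A$. Adjacent vertices have disjoint curves, and each curve encloses between $3$ and $2g-1$ marked points.

Write $\chi=\zeta\circ\vartheta$, with $\zeta$ linear and nonzero. The Zariski closure of the image of $B_n$ in $\mathrm{GL}(U)$ is generated by one-parameter unipotent subgroups, so it is irreducible. For each vertex $a$, the function
\[ b\longmapsto\zeta\big(b\cdot\vartheta(T_{y_a}^2)\big) \]
is a polynomial on this closure. It is not identically zero, because $\vartheta$ is ample. Only finitely many such functions occur, so some $b\in B_n$ makes all of them nonzero. After replacing $\chi$ by its conjugate under $b$, we may assume that $\chi(T_{y_a}^2)\ne0$ for every $a$.

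Set $\mu_a=T_{y_a}^{\pm2}$, with the sign chosen so that $\chi(\mu_a)>0$. Apply Lemma~\ref{lem:slide} with $\Lambda=\Gamma=N$. For large $m$, the composite of $EN^{(d)}\to A$ with $f_m$ strictly increases the height. So $\chi$ is good.

\step{2} The case $c\ge2$.

\medskip

The commutator map $N\times K_{c-1}\to K_c/K_{c+1}$ is bimultiplicative, and its image generates a subgroup of finite index. So there are $a\in N$ and $b\in K_{c-1}$ with $\chi([a,b])<0$. The element $z=[a^m,b^m]$ satisfies $\chi(z)=m^2\chi([a,b])$.

Choose twisted self-maps of the cocompact complex $EK_c^{(d)}$ for $a^{\pm1}$ and $b^{\pm1}$. Each changes heights by at most a constant $C$, because $\chi$ is $N$-invariant. Composing $4m$ of them gives a $z$-map $\phi$ that changes heights by at most $4Cm$. Then $z^{-1}\phi$ is a $K_c$-map that increases heights by at least $m^2|\chi([a,b])|-4Cm$. This is positive for large $m$, so $\chi$ is good.
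\end{proof}

\p{A sharpness lemma}
The negative halves of both main theorems come from the following.

\begin{lemma}\label{lem:sharp}
Let $g\ge2$. A nontrivial subgroup $K\le\SI_g$ that is normalized by the image of $B_{2g+1}$ does not have type $FP_{g-1}$.
\end{lemma}

\begin{proof}
By \cite{BCM}, the cohomological dimension $c$ of $K$ satisfies $1\le c\le g-1$. If $K$ had type $FP_{g-1}$, it would have type $FP$, and so $H^c(K;\Z K)\ne0$. Consider the $2g-1$ disjoint curves in $D$ that enclose the first $2j$ marked points, for $1\le j\le g$, or the points $2j+1$ and $2j+2$, for $1\le j<g$. The squares of their classes are linearly independent, so their twists generate a group $A\cong\Z^{2g-1}$ that acts faithfully on $V$. Then $L=K\rtimes A$ is a torsion-free subgroup of $\SMod_g$. The Hochschild--Serre spectral sequence gives $H^{c+2g-1}(L;\Z L)\cong H^c(K;\Z K)\ne0$. This is impossible, because $\SMod_g$ has virtual cohomological dimension $2g-1$ \cite{Harer}.
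\end{proof}

\p{The Johnson filtration}
Let $n=2g+1$ and $k\ge4$. Let $\Pi$ be the quotient of $\pi_1(\Sigma)$ by the $k$th term of its lower central series, and let $K$ be the kernel of $B_n\to\Aut(\Pi)$. Then $N/K$ is nilpotent.

An odd curve $c$ enclosing $2h+1$ points determines a symplectic subspace $S\subset V\otimes\Q$ of dimension $2h$. Let $\omega_S(u,v)$ be the pairing of the projections of $u$ and $v$ to $S$. Let $U$ be the span of the functions $(u,v)\mapsto\beta(u,v)^2$, where $\beta$ is an alternating form. By \cite{BMP}, the elements $T_c^2$ generate $N$. So the second Johnson homomorphism is defined on $N$. By Morita \cite[Proposition 1.1]{Morita}, it is a multiple of a homomorphism $\vartheta:N\to U$ with $\vartheta(T_c^2)=\omega_S^2$.

The homomorphism $\vartheta$ is ample. Indeed, $U$ is the sum of three distinct irreducible representations of $\Sp_{2g}$, indexed by the partitions $(2,2)$, $(1,1)$, and $(0)$. The last two consist of the functions divisible by $\ip{u,v}$. If $1\le h\le g-1$, then $\omega_S^2$ is not such a function, so its first component is nonzero. Contraction with the symplectic form takes $\omega_S^2$ to $(4h+2)\omega_S$, so the other two components are nonzero as well.

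\begin{lemma}\label{lem:weights}
Every homomorphism $N/K\to\R$ factors linearly through $\vartheta$.
\end{lemma}

\begin{proof}
Let $\mathfrak p$ be the Malcev Lie algebra of $\Pi$. Let $\mathbf G$ and $\mathbf U$ be the Zariski closures of the images of $B_n$ and $N$ in $\Aut(\mathfrak p)$. The standard generators act unipotently, so $\mathbf G$ is connected. A rational representation of a finite-index subgroup of $\Sp_{2g}(\Z)$ is algebraic on a subgroup of finite index \cite[Theorem 16.2]{BMS}. Hence $\mathbf G/\mathbf U\cong\Sp_{2g}$, and $\mathbf U$ is the unipotent radical of $\mathbf G$.

The Lie algebra $\mathfrak u$ of $\mathbf U$ is the Malcev Lie algebra of $N/K$. Let $\mathfrak u_j\subset\mathfrak u$ consist of the derivations that raise the lower central filtration of $\mathfrak p$ by at least $j$. Then $\mathfrak u=\mathfrak u_2$, the map $N\to\mathfrak u/\mathfrak u_3$ is the second Johnson homomorphism, and $[\mathfrak u,\mathfrak u]\subset\mathfrak u_3$. We must show that $\mathfrak u_3=[\mathfrak u,\mathfrak u]$.

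We use the Galois action on profinite braid groups \cite{Drinfeld,IM}. For each $\lambda\in\widehat\Z^\times$, it provides an automorphism $F$ of $\widehat F_n\rtimes\widehat B_n\subset\widehat B_{n+1}$ with the following properties. It preserves both factors. It takes each standard generator of $F_n$ to a conjugate of its $\lambda$th power. For each $j\le n$, it takes the full twist on the first $j$ strands to its $\lambda$th power.

Fix a prime $\ell$, and choose $\lambda$ whose $\ell$-adic component, which we also call $\lambda$, has infinite order. The group $\pi_1(\Sigma)$ consists of the words of even length in the quotient of $F_n$ by the squares of its generators. So $F$ acts on $\mathfrak p\otimes\Q_\ell$, normalizing $\mathbf G$ and therefore $\mathbf U$. Extend scalars to $\overline\Q_\ell$. On $V$, the element $F$ normalizes the symplectic group. We can thus write $F=\gamma z$, where $\gamma\in\mathbf G$ and $z$ acts on $V$ by a scalar $\mu$. Then $z$ acts on $\mathfrak u_j/\mathfrak u_{j+1}$ by $\mu^j$, and it commutes with the action of $\Sp_{2g}$ on $\mathfrak u^{\mathrm{ab}}$.

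Let $c$ enclose the first $2h+1$ points, and let $S$ be its subspace. Since $F(T_c)=T_c^\lambda$ and $S$ is the $(-1)$-eigenspace of $T_c$, the element $\gamma$ preserves $S$. The class of $\log T_c^2$ in $\mathfrak u^{\mathrm{ab}}$ is fixed by the centralizer of $T_c$, whose image is Zariski dense in $\Sp(S)\times\Sp(S^\perp)$. So $\gamma$ fixes this class, and $z$ multiplies it by $\lambda$. By \cite{BMP}, these classes generate $\mathfrak u^{\mathrm{ab}}$ as a representation, so $z$ acts on all of $\mathfrak u^{\mathrm{ab}}$ by $\lambda$. The nonzero quotient $\mathfrak u/\mathfrak u_3$ shows that $\lambda=\mu^2$. The eigenvalues of $z$ on $\mathfrak u_3$ have the form $\mu^j$ with $j\ge3$, and none of them equals $\lambda$. Hence $\mathfrak u_3$ maps to zero in $\mathfrak u^{\mathrm{ab}}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:johnson}]
For the first statement we may assume that $g\ge3$ and $k\ge4$. By Lemma~\ref{lem:weights} and Proposition~\ref{prop:main}, the group $K$ has type $F_{g-2}$. Its image in $\SI_g$ lies in $\SN_g(k)$. If $\SN_g(k)\le L\le\SI_g$, then the preimage $L\times\Z$ of $L$ in $N$ is an extension of a finitely generated nilpotent group by $K$. So $L\times\Z$ has type $F_{g-2}$, and so does $L$. The group $\SN_g(k)$ is nontrivial \cite{BCM}, so the second statement follows from Lemma~\ref{lem:sharp}.
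\end{proof}

\p{The Burau filtration}
Let $n'$ be the odd member of $\{n,n+1\}$. Let $V$ be the rational homology of the double cover for $n'$ marked points, and let $H\subset V$ be the subspace carried by the first $n$ of them. Modulo its radical, $H$ has dimension $2g$. For $a,b\in H$, we identify $a\wedge b$ and $a\cdot b$ with the operators
\[ u\mapsto\ip{u,a}b-\ip{u,b}a\qquad\text{and}\qquad u\mapsto\ip{u,a}b+\ip{u,b}a. \]

\begin{proof}[Proof of Theorem~\ref{thm:burau}]
Put $t=-e^s$, and let $\rho$ be the reduced Burau representation of $B_{n'}$ over $\Q[[s]]$, restricted to $B_n$. The unreduced representation of $B_n$ is $\rho$ if $n$ is even, and is the sum of $\rho$ and a trivial representation if $n$ is odd. So $\BI_n(j)$ is the kernel of $\rho$ modulo $s^j$. For $b\in\BI_n(j)$ write $\rho(b)\equiv I+s^jX_b$ modulo $s^{j+1}$, and let $\mathfrak g_j$ be the rational span of the operators $X_b$. Commutators of braids give brackets of operators.

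The image of $X_b$ lies in $H$. By Squier \cite{Squier}, $\rho$ preserves a form that is sesquilinear for $s\mapsto-s$; suitably normalized, it reduces to $\ip{\ ,\ }$ modulo $s$. It follows that $\mathfrak g_j\subset\wedge^2H$ for odd $j$ and $\mathfrak g_j\subset\Sym^2H$ for even $j$. Also, $\det\rho(b)$ is an integer power of $e^s$, so $\mathfrak g_j$ is traceless for $j\ge2$.

Define $\vartheta:N\to\wedge^2H$ by $\vartheta(b)=X_b$ for $j=1$. If $c$ encloses $2h+1$ points, then $\rho(T_c^2)$ acts by $t^{4h+2}$ on the summand carried by its interior and trivially on the orthogonal complement. So $\vartheta(T_c^2)$ is $4h+2$ times the projection onto the corresponding subspace $S$. Fix $1\le h\le g-1$. For odd $n$ these projections span $\wedge^2H$, since they have nonzero components in both irreducible summands. For even $n$, apply the odd case to three subdisks that each omit one marked point. This gives $\wedge^2H'$ for three independent hyperplanes $H'\subset H$, and these span $\wedge^2H$. Thus $\vartheta$ is ample and $\mathfrak g_1=\wedge^2H$.

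Given $a,a'\in H$ with $\ip{a,a'}=0$, choose $b,b'\in H$ with $\ip{b,b'}=1$ and $\ip{a,b'}=\ip{b,a'}=0$. This is possible because $g\ge2$. A direct computation gives
\[ [a\wedge b,\,b'\wedge a']=-a\cdot a'\qquad\text{and}\qquad[a\wedge b,\,b'\cdot a']=-a\wedge a'. \]
The elements $a\cdot a$ span $\Sym^2H$, and when $a'=a$ the operator $b'\wedge a'$ is traceless. The elements $a\wedge a'$ span the traceless part of $\wedge^2H$. By induction, $\mathfrak g_{j+1}=[\mathfrak g_1,\mathfrak g_j]$ for all $j\ge1$.

By descending induction on $j$, a homomorphism $N/\BI_n(k)\to\R$ therefore vanishes on $\BI_n(j)$ for $2\le j\le k$. So it factors linearly through $\vartheta$, and Proposition~\ref{prop:main} shows that $\BI_n(k)$ has type $F_{g-2}$.

It remains to prove the last statement. The group $\BI_n$ retracts onto $\SI_g$, which does not have type $FP_{g-1}$. If $n$ is odd and $k\ge2$, then no nontrivial power of $T_{\partial D}^2$ lies in $\BI_n(k)$. So $\BI_n(k)$ embeds in $\SI_g$. It is nontrivial because $\BI_n$ is not nilpotent, and Lemma~\ref{lem:sharp} applies.
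\end{proof}

\end{document}
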